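\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ree}{Ree}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Norm}{N}
\DeclareMathOperator{\Cent}{C}

\title[Recognising and presenting the small Ree groups]{Recognising and presenting the small Ree groups without oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{black box groups, constructive recognition, short presentations, Ree groups}

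\begin{document}

\begin{abstract}
We give polynomial time Las Vegas algorithms that constructively recognise the Ree groups ${}^2\mathrm{G}_2(q)$, $q=3^{2m+1}>3$, among all black box groups, and that write their elements as words. No discrete logarithm oracle is used, and nothing is assumed about the input group.

The output is verified with a new presentation. We prove that ${}^2\mathrm{G}_2(q)$ has a presentation with boundedly many generators and relations and total length $O(\log q)$. This removes the only exception from a theorem of Guralnick, Kantor, Kassabov and Lubotzky.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Ree(q)={}^2\mathrm{G}_2(q)\leqslant\GL(7,q)$, where $q=3^{2m+1}$ and $m>0$. We study two problems about a finite group $\gen{X}$.
\begin{enumerate}
\item \emph{Constructive recognition}: find an isomorphism $\gen{X}\to\Ree(q)$ that is \emph{effective}, meaning that it and its inverse can be evaluated in Las Vegas polynomial time.
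\item \emph{Constructive membership}: write a given element as a straight line program (SLP) in $X$, if it lies in $\gen{X}$.
\end{enumerate}

B\"a\"arnhielm \cite{Baa} solves both in polynomial time under three hypotheses: the group is given in its natural representation, it is known to be isomorphic to $\Ree(q)$, and a discrete logarithm oracle is available. Constructive membership in other matrix representations of odd characteristic is covered by \cite{BBS}, again with number theoretic oracles. The black box algorithms of \cite{KM} exclude rank one, and the recent one for the Suzuki groups \cite{BB} takes time at least linear in $q$.

Our main result removes all three hypotheses.

\begin{thm}\label{main}
There is a polynomial time Las Vegas algorithm, using no oracle beyond the group operations, that takes an arbitrary black box group $\gen{X}$ and has the following properties.
\begin{enumerate}
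\item It either fails, or returns $q$ and an effective isomorphism $\Psi:\gen{X}\to\Ree(q)$. If $\gen{X}$ is isomorphic to some $\Ree(q)$, it succeeds with probability at least $1/2$.
\item On success it also returns six elements, as SLPs in $X$. A polynomial time Las Vegas algorithm then writes any $g\in\gen{X}$ as a word of length $O(\log q)$ in these elements. For $g\notin\gen{X}$ in a black box overgroup, this second algorithm always fails.
\item If moreover $\gen{X}\leqslant\GL(7,q)$, then $\Psi$ can be taken to be conjugation by a matrix. Constructive membership testing, negative answers included, is then deterministic polynomial time.
\end{enumerate}
\end{thm}

Discrete logarithms are avoided by combining the work of Borovik and Yal\c{c}\i nkaya on $\PSL(2,q)$ \cite{BY18,BY20} with Ryba's reduction to involution centralisers \cite{HLORW}. The difficulty is to prove that the computed map is a homomorphism when nothing is known about $\gen{X}$. For this we need a short presentation. The \emph{length} of a presentation is the number of generators plus the total word length of the relators.

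\begin{thm}\label{pres}
There is an absolute constant $c$ such that $\Ree(q)$ has a presentation with at most $c$ generators and relations, and of length at most $c\log q$.

Given a primitive element of $\F_{q^2}$, such a presentation can be constructed, with matrices for its generators, in Las Vegas polynomial time. Without a primitive element, the same holds for a presentation of length $(\log q)^{O(1)}$.
\end{thm}

Guralnick, Kantor, Kassabov and Lubotzky \cite[Theorem A]{GKKL} found bounded presentations of length $O(\log r+\log q)$ for all non-abelian simple groups of rank $r$ over $\F_q$ except $\Ree(q)$. By Theorem \ref{pres} there is no exception. With \cite[Theorem 8.3]{BGKLP}, it follows that every finite group of order $s$ has a presentation of length $O(\log^3 s)$. This proves the Short Presentation Conjecture of \cite{BS,BGKLP}.

Hulpke, Kassabov, Seress and Wilson have announced a short presentation of $\Ree(q)$ in talks since 2020. According to \cite{GKL}, it had not appeared by August 2026. We have not seen it, and do not know its method, its length or its number of relations.

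In Section \ref{s:ree} we define a group $\Gamma$ by amalgamating the $2$-local subgroups of $\Ree(q)$. In Section \ref{s:cover} we use the entropy of a random walk to show that, for large $q$, the group $\Gamma$ is finite of order $\exp(o(\log^2q))$. A group this small has few possible chief factors, and in Sections \ref{s:rep} and \ref{s:pres} we remove the unwanted ones with boundedly many relations. That step uses the classification of finite simple groups. The algorithms are given in Sections \ref{s:mem} and \ref{s:rec}.

\section{Preliminaries}

\subsection{Complexity}
For black box groups, SLPs and Las Vegas algorithms, see \cite{Ser}. Polynomial time means that the numbers of group operations and bit operations are polynomial in $|X|$, the encoding length and $\log q$. Nearly uniform random elements, with their SLPs, are provided by \cite{Bab}. We never compute element orders. A known multiple of the order of an element suffices to find the parity of the order, and then either an involution or a square root in the cyclic group it generates.

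\subsection{Recognition of $\PSL(2,q)$}
We use the following case of \cite[Theorem 1.3]{BY18} and \cite[Theorem 3, Corollary 4 and the subsequent paragraph]{BY20}.

\begin{thm}[Borovik and Yal\c{c}\i nkaya]\label{BY}
Given a black box group isomorphic to $\PSL(2,q)$, where $q\geqslant27$ is a power of $3$, a polynomial time Las Vegas algorithm constructs an isomorphism from $\PSL(2,q)$ onto it. The isomorphism and its inverse can be evaluated in probabilistic polynomial time.
\end{thm}

\subsection{Notation}
\begin{itemize}
\item Throughout, $n=2m+1$, $q=3^n$ and $\theta=3^{m+1}$. Asymptotic notation refers to $q\to\infty$, and logarithms are natural.
\item $\Fb$ is the algebraic closure of $\F_3$, and $\varphi$ is the map $x\mapsto x^3$.
\item $\mathfrak A$ is the natural module of $\SL(2,q)$, and $\mathcal S^c$ is the $c$-th symmetric power.
\item $\Ent$ denotes Shannon entropy and $\Ex$ denotes expectation.
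\end{itemize}

\section{The small Ree groups}\label{s:ree}

Let $G=\Ree(q)$ be the standard copy of \cite[Section 3]{Baa}. It is generated by a unitriangular group $U$, a diagonal group $H=\{h(\lambda)\mid\lambda\in\F_q^\times\}$ and an antidiagonal involution $\Upsilon$, and it is preserved by $\varphi$. Put $B=UH$, $j=h(-1)$ and $C=\Cent_G(j)$. Let $H_0$ be the subgroup of index $2$ in $H$. The following facts are standard; see \cite{Ward}, \cite[Section 3]{Baa} and \cite{AG}.

\begin{pr}\label{facts}\leavevmode
\begin{enumerate}
\item $G$ is simple of order $q^3(q^3+1)(q-1)$, with trivial Schur multiplier. The group $U$ is a Sylow $3$-subgroup with normaliser $B$, and distinct conjugates of $U$ meet trivially.
\item $U_1=U$, $U_2=U'$, $U_3=\mathrm Z(U)$, $U_4=1$ is a central series. On $U_i/U_{i+1}\cong\F_q$ the element $h(\lambda)$ acts as multiplication by $\xi^{d_i}$, where $\xi=\lambda^{\theta-2}$ and $(d_1,d_2,d_3)=(1,\theta+1,\theta+2)$. The map $\lambda\mapsto\xi$ is bijective, and $H_0$ is faithful on each factor.
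\item $G=B\cup B\Upsilon U$. This decomposition can be read off from the entries of a matrix, which gives a deterministic test for membership in $G$.
\item All involutions are conjugate. The subgroup $C=\gen{j}\times L$ is maximal and contains $\Upsilon$. Here $L\cong\PSL(2,q)$, and $(U\cap L)H_0$ is a Borel subgroup of $L$.
\item A Sylow $2$-subgroup is elementary abelian of order $8$. Its normaliser has order $168$ and induces the Frobenius group of order $21$ on it.
\item The natural module is $V_3\oplus V_4$ as a $C$-module, where $V_3$ is the fixed space of $j$. If $L$ is identified with $\PSL(2,q)$ so that $V_3\cong\mathcal S^2(\mathfrak A)$, then $V_4\cong\mathfrak A\otimes\mathfrak A^{\varphi^{m+1}}$.
\end{enumerate}
\end{pr}

The twist in (6) is determined by the diagonal entries of the elements of $H_0$. These have the form $1,\nu^{\pm2}$ on $V_3$ and $\nu^{\pm1\pm\theta}$ on $V_4$. We fix such an identification, with $U\cap L$ upper unitriangular and $H_0$ diagonal.

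\begin{lem}\label{parity}
A random element of $G$ has even order with probability greater than $1/5$. The product of a fixed and a random involution has even order with probability greater than $1/5$, and likewise for odd order.
\end{lem}
\begin{proof}
The normaliser of $H$ is dihedral of order $2(q-1)$, and distinct conjugates of $H$ share at most two elements \cite[Section 3]{Baa}. So these conjugates contain $q^3(q^3+1)(q-3)/4$ elements of even order greater than $2$, and as many of odd order greater than $1$. Each is a product of two involutions in at least $q-1$ ways. There are $q^2(q^2-q+1)$ involutions, and the bounds follow since $q\geqslant27$.
\end{proof}

\subsection{The $2$-local amalgam}
Fix subgroups $\gen{j}<Q<E$ of orders $2,4,8$, and put $N=\Norm_G(E)$. Then $N$ is transitive on the $21$ flags of the Fano plane of subgroups of $E$. Choose $\tau\in N$ of order $3$ that permutes the involutions of $Q$ cyclically.

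We have $\Cent_G(Q)=AE$, where $A\leqslant L$ is cyclic of order $(q+1)/4$, which is prime to $6$. Moreover $\Norm_G(Q)=A\rtimes E\gen{\tau}$, so there is an integer $k$ with $a^\tau=a^k$ for all $a\in A$. The dihedral subgroup $A(E\cap L)$ is maximal in $L$, so $C=\gen{A,C\cap N}$.

\begin{lem}\label{exponent}
There are signs $\epsilon_1,\epsilon_2$ such that $2k\equiv\epsilon_1+\epsilon_2\theta\pmod{|A|}$.
\end{lem}
\begin{proof}
A generator $a$ of $A$ has eigenvalues $1,\nu^{\pm2}$ on $V_3$ and $\nu^{\pm1\pm\theta}$ on $V_4$, where $\nu$ has order $|A|$. The eigenvalues of $a^\tau$ on $[V_3,Q]$ are $\nu^{\pm2k}$. They are also those of $a$ on $[V_3,Q]\tau^{-1}\leqslant V_4$.
\end{proof}

Define
\[
\Gamma=(C*_{C\cap N}N)\big/\gen{\!\gen{\,\tau^{-1}a\tau a^{-k}\mid a\in A\,}\!},\qquad K=\ker(\Gamma\to G).
\]
We regard $C$ and $N$ as subgroups of $\Gamma$. Note that $\Gamma=\gen{N,A}$. The normal closure of $N\cap L\cong\mathrm{Alt}(4)$ in $N$ is $N$, so $\Gamma$ is the normal closure of $L$. Hence $\Gamma$ is perfect, and $L$ embeds in every non-trivial quotient of $\Gamma$.

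Let $\Delta$ be the simplicial complex of sets of pairwise commuting involutions of $G$.

\begin{pr}\label{tits}
The complex $\Delta$ is connected, and $K\cong\pi_1(\Delta)$.
\end{pr}
\begin{proof}
The group $G=\gen{C,N}$ is flag-transitive on the geometry of its subgroups of orders $2,4,8$, so this geometry is connected. By construction, $\Gamma$ is the universal completion of the amalgam of the stabilisers $C$, $\Norm_G(Q)$ and $N$. By Tits' lemma \cite{Tits}, $K$ is the fundamental group of the order complex of the geometry. Now send each simplex of $\Delta$ to the subgroup it generates. The simplices sent into a given subgroup form a full simplex, so this map is a homotopy equivalence \cite[Proposition 1.6]{Qui}.
\end{proof}

\section{Covers of the commuting complex}\label{s:cover}

This section proves the following.

\begin{thm}\label{small}
For large $q$ the group $K$ is finite, and $\log|K|=o(n^2)$.
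\end{thm}

We run a random walk on a cover of $\Delta$, and ask how uncertain its last step is when its endpoint is known. The local structure makes this uncertainty grow by a constant at every step. A spectral gap keeps it at $o(n)$ until the walk has nearly filled the cover. So the cover is nearly filled after $o(n)$ steps. The use of entropy increments goes back to \cite{KV}, and entropy is played against a spectral gap, in a different setting, in \cite{Sal}.

\subsection{Local structure}
Let $Y$ be the $1$-skeleton of a connected cover of $\Delta$. It is regular of degree $D=q(q-1)$. Call a lift of the three involutions of a four-group a \emph{line}, and a lift of the seven involutions of a Sylow $2$-subgroup a \emph{plane}. For $y\in Y$, let $R_y$ be the graph on the lines through $y$, two being adjacent if they lie in a plane. It is isomorphic to the commuting graph of the involutions of $L$.

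\begin{lem}\label{local}
The graph $R_y$ has $D/2$ vertices and degree $v=(q+1)/2$. Two distinct vertices have at most one common neighbour. Each edge lies in one triangle, and the triangles are the planes through $y$. Apart from the simple eigenvalue $v$, all eigenvalues have absolute value at most $\sqrt q$.
\end{lem}
\begin{proof}
Involution centralisers in $L$ are dihedral of order $q+1$, which gives the counts. An involution of $L\cong\Omega(3,q)$ is determined by its axis in $V_3$, and distinct involutions commute exactly when their axes are perpendicular. So $R_y$ is an induced subgraph of the polarity graph of a projective plane of order $q$. The eigenvalues of the latter, with its loops, are $q+1$ (once) and $\pm\sqrt q$. Now use interlacing.
\end{proof}

The next argument is Garland's method \cite{Gar}, in the form of \cite{Opp}.

\begin{lem}\label{gap}
Let $P$ be the simple random walk operator on $\ell^2(Y)$. Let $\Pi$ be the projection onto the constants if $Y$ is finite, and $\Pi=0$ otherwise. For large $q$ we have $\|P-\Pi\|\leqslant3/\sqrt q$.
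\end{lem}
\begin{proof}
The graph induced on the neighbours of $y$ arises from $R_y$ by replacing each vertex by two adjacent twins. So it has degree $q+2$, and its non-trivial normalised eigenvalues have absolute value at most $\lambda=(2\sqrt q+1)/(q+2)$. Apply this to the restrictions of $f\in\ell^2(Y)$ and sum over $y$. This gives
\[
-\lambda\|f\|^2\leqslant\gen{Pf,f}\leqslant\lambda\|f\|^2+(1-\lambda)\|Pf\|^2 .
\]
Hence the spectrum of $P$ lies in $[-\lambda,\lambda/(1-\lambda)]\cup\{1\}$. If $1$ occurs, it is isolated and so is an eigenvalue. Its eigenfunctions are constant, because $Y$ is connected.
\end{proof}

The following is a weighted Moore bound, proved in the spirit of \cite{AHL,BR}.

\begin{lem}\label{moore}
Let $\pi$ be a probability distribution on $R_y$. Give each triangle $F$ a weight $e(F)\geqslant0$, such that $\sum_{F\ni\ell}e(F)\leqslant\pi(\ell)$ for each vertex $\ell$. Then
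\[
\Ent(\pi)\geqslant2\sum_{\ell}\sum_{F\ni\ell}e(F)\log\frac{\pi(\ell)}{e(F)}+\frac1{13}\sum_\ell\sum_{F\ni\ell}e(F).
\]
\end{lem}
\begin{proof}
Call the first double sum $a$. Choose $\ell$ according to $\pi$, and put $s=\sum_{F\ni\ell}e(F)/\pi(\ell)$. Given $\ell$, choose $F_1,F_2$ independently. Each equals the triangle $F\ni\ell$ with probability $e(F)/\pi(\ell)$, and is empty with probability $1-s$.

If $F_i$ is empty, put $\ell_i=\ell$. Otherwise choose $\ell_i$ uniformly from $F_i\setminus\{\ell\}$. These choices are independent, except that we require $\ell_1\ne\ell_2$ when $F_1,F_2$ are the same triangle. Each $\ell_i$ has distribution $\pi$, since each triangle $F$ moves mass $e(F)$ out of, and into, each of its vertices.

Let $P_0,P_1,P_2$ be the probabilities that exactly one $F_i$ is empty, that they are equal triangles, and that they are distinct triangles. The triple $(\ell,\ell_1,\ell_2)$ determines $F_1$ and $F_2$, so
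\[
\Ent(\ell,\ell_1,\ell_2)=\Ent(\pi)+2a-2\Ex[(1-s)\log(1-s)]+(P_0+P_1+2P_2)\log2 .
\]
The third term, with its sign, is at least $2\Ex[s(1-s)]=P_0$.

If $\ell_1=\ell_2$, then $\ell=\ell_1$. If $\ell_1,\ell_2$ are distinct and non-adjacent, then $\ell$ is their only common neighbour. They are adjacent exactly in the cases counted by $P_0$ and $P_1$. In the first, $\ell$ is one of them. In the second, $\ell$ is the third vertex of their triangle. Gibbs' inequality, with weights $1/5,1/5,3/5$ on these three vertices, gives
\[
\Ent(\ell,\ell_1,\ell_2)\leqslant2\Ent(\pi)+P_0\log5+P_1\log(5/3).
\]
Therefore
\[
\Ent(\pi)\geqslant2a+P_0(1-\log(5/2))+P_1\log(6/5)+P_2\log4 .
\]
The coefficients of $P_0,P_1,P_2$ exceed $1/13$, and $P_0+P_1+P_2\geqslant\Ex[s]$.
\end{proof}

\subsection{Flips}
Let $y_0,y_1,\dotsc$ be the simple random walk on $Y$ from a fixed vertex. For $t\geqslant1$, let $\ell_t$ be the line through $y_{t-1}$ and $y_t$. Let $\pi_{t,y}$ be the distribution of $\ell_t$ given $y_t=y$. Put
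\[
p_t=\pi_{t,y_t}(\ell_t),\qquad g_t=\Ex[-\log p_t]=\Ent(\ell_t\mid y_t)\leqslant2\log q .
\]
Thus $p_t$ is a function of $(y_{t-1},y_t)$.

Let $I_t$ be the event that $\ell_t$ and $\ell_{t+1}$ are at distance exactly $2$ in $R_{y_t}$. By Lemma \ref{local}, it is independent of $y_0,\dotsc,y_t$ and has probability
\[
\sigma=\frac{v(v-2)}{D/2}=\frac12-O(1/q).
\]

Suppose that $I_t$ holds. Let $\mathfrak m$ be the common neighbour of $\ell_t$ and $\ell_{t+1}$, and let $F_t$ be the plane containing $\mathfrak m$ and $\ell_{t+1}$. The vertices $y_{t-1}$ and $y_{t+1}$ lie outside $\mathfrak m$, in distinct planes through $\mathfrak m$. So we may replace $y_t$ by either of the other two points of $\mathfrak m$. The new path again satisfies $I_t$, with the same $\mathfrak m$ and $F_t$. This divides the paths $(y_0,\dotsc,y_{t+1})$ satisfying $I_t$ into \emph{flip classes} of three equally likely paths.

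Within a flip class, $\ell_{t+1}$ runs over the three lines of $F_t$ through $y_{t+1}$. Hence
\[
e_y(F)=\Pr[I_t,\ F_t=F,\ \ell_{t+1}=\ell\mid y_{t+1}=y]
\]
is the same for the three vertices $\ell$ of the triangle $F$ of $R_y$. On $I_t$, define
\[
\kappa_t=e_{y_{t+1}}(F_t)/p_{t+1}.
\]
This is the probability of the observed plane given $(\ell_{t+1},y_{t+1})$. The next lemma shows that it is rarely much larger than $p_t+5/q$.

\begin{lem}\label{hash}
We have $\Ex\bigl[\sqrt{\kappa_t/(p_t+5/q)}\bigm|I_t\bigr]\leqslant1$.
\end{lem}
\begin{proof}
Let $\tilde\kappa$ be the value of $\Pr[I_t,\ F_t=F\mid y_t,y_{t+1}]$ at $F=F_t$. Summing over $F$ gives
\[
\Ex[1_{I_t}\kappa_t/\tilde\kappa\mid y_t,y_{t+1}]\leqslant\Pr[I_t\mid\ell_{t+1},y_{t+1}],
\]
so $\Ex[\kappa_t/\tilde\kappa\mid I_t]\leqslant1$. By the Cauchy--Schwarz inequality, it now suffices to prove that $\Ex[\tilde\kappa\mid I_t,y_t,\ell_t]\leqslant p_t+5/q$.

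By the Markov property, $\tilde\kappa=\sum\pi_{t,y_t}(\ell^*)$. The sum is over those $\ell^*$ at distance $2$ from $\ell_{t+1}$ whose common neighbour $\mathfrak m^*$ with $\ell_{t+1}$ lies in $F_t$. The term $\ell^*=\ell_t$ is $p_t$. Fix $\ell^*\ne\ell_t$, and count the $\ell_{t+1}$ for which $\ell^*$ contributes.

If $\mathfrak m^*=\mathfrak m$, then $\mathfrak m$ is the common neighbour of $\ell_t$ and $\ell^*$, which leaves at most $v$ choices. Otherwise $\mathfrak m$ is one of the $v$ neighbours of $\ell_t$, and $\mathfrak m\ne\ell^*$. It determines $\mathfrak m^*$ as the common neighbour of $\mathfrak m$ and $\ell^*$, and then $\ell_{t+1}$ as the common neighbour of $\mathfrak m$ and $\mathfrak m^*$. So $\ell^*$ contributes with probability at most $2v/(v(v-2))\leqslant5/q$.
\end{proof}

\begin{lem}\label{growth}
We have $g_{t+1}\geqslant2\sigma\bigl(g_t-\Ex[\log(1+5/(qp_t))]\bigr)+\sigma/13$.
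\end{lem}
\begin{proof}
Apply Lemma \ref{moore} to $\pi_{t+1,y}$ and $e_y$, and average over $y=y_{t+1}$. This gives $g_{t+1}\geqslant2\sigma\,\Ex[-\log\kappa_t\mid I_t]+\sigma/13$. By Lemma \ref{hash} and Jensen's inequality, the expectation is at least $\Ex[-\log(p_t+5/q)\mid I_t]$. Finally, $p_t$ is independent of $I_t$.
\end{proof}

\subsection{Large covers}
Throughout this subsection, $q$ runs through an infinite sequence, and we assume that there are integers $T=T(q)\to\infty$ with $|Y|\geqslant q^{2T+1}$. The graph $Y$ may be infinite.

\begin{lem}\label{moment}
For large $q$ and $1\leqslant t\leqslant T$, we have $\Ex[p_t^{-1/2}]\leqslant4\sqrt q$.
\end{lem}
\begin{proof}
Let $\mu_t$ be the distribution of $y_t$. Its support has size at most $q^{2T}$. By Bayes' rule, $p_t\geqslant\mu_{t-1}(y_{t-1})/(D\mu_t(y_t))$. So Lemma \ref{gap} gives
\[
\Ex[p_t^{-1/2}]\leqslant\sqrt D\,\gen{P\sqrt{\mu_{t-1}},\sqrt{\mu_t}}\leqslant q\bigl(3/\sqrt q+q^{2T}/|Y|\bigr)\leqslant4\sqrt q.\qedhere
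\]
\end{proof}

\begin{lem}\label{hop}
For every $\alpha>0$, we have $\max_{t\leqslant T/2}\Pr[p_t\leqslant q^{-\alpha}]\to0$.
\end{lem}
\begin{proof}
Call an exponent $\gamma>0$ \emph{good} if $\Pr[p_t\leqslant q^{-\gamma}]\to0$ along every subsequence and for every choice of $t=t(q)$ with $T-t\to\infty$. By Lemma \ref{moment}, every $\gamma>1$ is good. Let $\delta\leqslant1$ be the infimum of the good exponents. It suffices to show that $\delta=0$, so suppose that $\delta>0$.

After passing to a subsequence, there are $\beta>0$ and $t_0=t_0(q)$ such that $T-t_0\to\infty$ and $\Pr[p_{t_0}\leqslant q^{-0.8\delta}]\geqslant\beta$. Fix an integer $J>1/\beta$ and numbers
\[
0.8\delta=\gamma_0>\gamma_1>\dots>\gamma_J=0.6\delta .
\]
For $0\leqslant i\leqslant J$, let $\mathcal E_i$ be the event that
\[
p_{t_0+i}\leqslant q^{-\gamma_i}\qquad\text{and}\qquad p_s>q^{-\gamma_J}\ \text{ for }t_0\leqslant s<t_0+i .
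\]
These events are disjoint, and $\Pr[\mathcal E_0]\geqslant\beta$. We obtain a contradiction by showing that $\Pr[\mathcal E_{i+1}]\geqslant\Pr[\mathcal E_i]-o(1)$ for each $i<J$.

Put $t=t_0+i$. On $I_t$, choose uniformly one of the other two paths of the flip class, and mark its quantities by primes. The original and the primed path are exchangeable. By Lemma \ref{hash} and Markov's inequality, for fixed $\gamma'<\gamma\leqslant1$ we have
\begin{equation}\label{e:a}
\Pr[I_t,\ p_t\leqslant q^{-\gamma},\ \kappa_t>q^{-\gamma'}]\to0 .
\end{equation}
Given $y_{t+1}=y$, write $\pi=\pi_{t+1,y}$. The pair $(\ell_{t+1},\ell'_{t+1})$ equals a given ordered edge $(\ell,\ell')$ of a triangle $F$ with probability $e_y(F)/2$. In that case $p'_{t+1}/\kappa_t=\pi(\ell)\pi(\ell')/e_y(F)$. Hence $\Ex[1_{I_t}p'_{t+1}/\kappa_t]\leqslant1/2$. Together with \eqref{e:a}, this gives
\begin{equation}\label{e:b}
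\Pr[I_t,\ p_t\leqslant q^{-\gamma_i},\ p'_{t+1}>q^{-\gamma_{i+1}}]\to0 .
\end{equation}

We also claim that
\begin{equation}\label{e:c}
\Pr[I_t,\ p_t\leqslant q^{-\gamma_J},\ p'_t\leqslant q^{-\gamma_J}]\to0 .
\end{equation}
By \eqref{e:a}, and since $1.05\delta$ is good, it suffices to bound the probability that $I_t$ holds with
\[
\kappa_t,\kappa_t'\leqslant q^{-0.55\delta}\qquad\text{and}\qquad p_{t+1},p'_{t+1}>q^{-1.05\delta}.
\]
Given $y_{t+1}=y$, let $\mathcal B$ be the set of lines with $\pi(\ell)>q^{-1.05\delta}$. The probability is then at most $q^{-0.55\delta}\sum\min(\pi(\ell),\pi(\ell'))$, where the sum is over the edges $\{\ell,\ell'\}$ inside $\mathcal B$. Put $\mathcal B_s=\{\ell\in\mathcal B\mid\pi(\ell)>s\}$. Since $R_y$ has no $4$-cycle, $\mathcal B_s$ spans at most $|\mathcal B_s|^{3/2}$ edges. So the sum is at most
\[
\int_0^1|\mathcal B_s|^{3/2}\,ds\leqslant|\mathcal B|^{1/2}\int_0^1|\mathcal B_s|\,ds\leqslant q^{0.525\delta}.
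\]
This proves \eqref{e:c}.

Discard every flip class that contains an ordered pair of paths as in \eqref{e:b} or \eqref{e:c}. These classes have total probability $o(1)$. Suppose that a remaining class contains a path satisfying $\mathcal E_i$. Its other two paths have the same values $p_s$ for $s<t$. They also satisfy $p_t>q^{-\gamma_J}$ and $p_{t+1}\leqslant q^{-\gamma_{i+1}}$. So both satisfy $\mathcal E_{i+1}$, and neither satisfies $\mathcal E_i$. Therefore
\[
\Pr[\mathcal E_{i+1}]\geqslant2\Pr[\mathcal E_i\cap I_t]-o(1)=2\sigma\Pr[\mathcal E_i]-o(1),
\]
and $2\sigma\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Let $Y$ come from the universal cover, so that $|Y|\geqslant|K|$ by Proposition \ref{tits}. If the theorem is false, there is $\varepsilon>0$ such that $|Y|\geqslant q^{2T+1}$, with $T=2\lfloor\varepsilon n\rfloor$, for infinitely many $q$. The following estimates are uniform in $1\leqslant t\leqslant T/2$.

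Since $\Ex[1/p_t]\leqslant q^2$, for every $\alpha>0$ we have
\[
g_t\leqslant\alpha\log q+2\Pr[p_t\leqslant q^{-\alpha}]\log q+1 .
\]
So $g_t=o(n)$ by Lemma \ref{hop}.

On the other hand, $\log(1+5s)\leqslant6s^{1/4}$ for $s\geqslant0$. By the Cauchy--Schwarz inequality and Lemmas \ref{moment} and \ref{hop},
\[
\Ex[\log(1+5/(qp_t))]\leqslant5q^{-1/2}+12\Pr[p_t\leqslant q^{-1/2}]^{1/2}=o(1).
\]
Lemma \ref{growth} now gives $g_{t+1}\geqslant g_t+1/27$ for large $q$. Hence $g_{T/2}\geqslant(T/2-1)/27$, which contradicts $g_{T/2}=o(n)$.
\end{proof}

\section{Representations of small degree}\label{s:rep}

We show that every small projective representation of $\Gamma$ in characteristic $3$ gives rise to the natural module of $G$. The first lemma builds a module from local data, as with the sheaves of Ronan and Smith \cite{RS}.

\begin{lem}\label{fano}
Let $W\cong V_3\otimes\Fb$ be a $C$-submodule of an $\Fb\Gamma$-module. If $\tau$ preserves the $Q$-fixed subspace of $W$, then $W$ generates a $\Gamma$-submodule of dimension $7$.
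\end{lem}
\begin{proof}
The $Q$-fixed subspace $W_Q$ is $1$-dimensional, and is invariant under $\Norm_N(Q)=E\gen{\tau}$. So we may define $W_{Q^g}=W_Qg$ for $g\in N$. These seven spaces afford the seven non-trivial characters of $E$. Their sum $\Sigma$ is therefore $7$-dimensional, and it is $N$-invariant.

The module $W$ is the sum of the three $W_{Q'}$ with $j\in Q'$. Every four-group in $E$ meets $Q$ non-trivially, so $\Sigma=W+W\tau+W\tau^2$. Each summand is $A$-invariant, because $\tau$ normalises $A$. As $\Gamma=\gen{N,A}$, the result follows.
\end{proof}

\begin{pr}\label{rigid}
Let $\rho:\Gamma\to\PGL(d,\Fb)$ be non-trivial, where $14d<n$. Then $\ker\rho\leqslant K$.
\end{pr}
\begin{proof}
Let $\mathcal M=\End(\Fb^d)$, which is a $\Gamma$-module by conjugation. We shall find the natural module of $G$ inside $\End(\mathcal M)$.

\emph{Step 1: weights.} The restriction of $\rho$ to $L$ lifts to a non-trivial representation of $\SL(2,q)$. Its composition factors have the form $\bigotimes_{i\in\Z/n}\mathcal S^{c_i}(\mathfrak A)^{\varphi^i}$ with $0\leqslant c_i\leqslant2$. Let $I$ be the set of $i$ such that $c_i\ne0$ in some factor. Then $1\leqslant|I|\leqslant d$, so some element of $2I\subseteq\Z/n$ is preceded by $13$ residues outside $2I$.

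Twisting $\rho$ by $\varphi$ translates $I$ and does not change $\ker\rho$. So we may assume that
\[
0\in I\subseteq\{0,\dotsc,n-7\}\setminus\{m-6,\dotsc,m\}.
\]
The diagonal torus of $\SL(2,q)$ acts on $\mathcal M$ with weights $\mu=\sum_{i\in I}b_i3^i$, where $|b_i|\leqslant4$. Hence $|\mu|<q/300$. Since $0\in I$, the weight $2$ occurs. For $i\in I$, the residue of $i+m+1$ modulo $n$ lies between $1$ and $n-7$. So for each weight $\mu$ there is an integer $\mu^*$ with
\begin{equation}\label{e:star}
\theta\mu\equiv\mu^*\pmod{q+1},\qquad 3\mid\mu^*,\qquad|\mu^*|<q/300 .
\end{equation}

\emph{Step 2: extension to $\SL(2,\Fb)$.} Results of this kind are well known (compare \cite{CPSK}); we give a direct argument. The action of a root subgroup on $\mathcal M$ can be written uniquely as $u(x)=\sum_{r=0}^{q-1}x^rE_r$ for $x\in\F_q$. The operator $E_r$ shifts weights by $\pm2r$ modulo $q-1$, and two weights differ by less than $q/150$. Hence $E_r=0$ for $q/300\leqslant r\leqslant q/3$.

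From $u(x+y)=u(x)u(y)$ we get $E_{q/3}E_{r-q/3}=\binom{r}{q/3}E_r$ for $q/3\leqslant r<q$. The binomial coefficient is prime to $3$, so these $E_r$ vanish too. Thus both root subgroups act by polynomials of degree less than $q/300$.

Steinberg's defining relations for $\SL_2$ over a field \cite[\S6]{St} now become identities between Laurent polynomials, with all exponents smaller than $q/10$ in absolute value. They hold on $\F_q^\times$, so they hold identically. This extends $\mathcal M$ to a rational $\SL(2,\Fb)$-module with the same integer weights. The element $j$ commutes with every $E_r$, and so with $\SL(2,\Fb)$.

\emph{Step 3: the Lie algebra.} The Lie algebra $\mathfrak{sl}_2(\Fb)$ is simple. It acts non-trivially on $\mathcal M$, because the weight $2$ occurs. So its image $W\leqslant\End(\mathcal M)$ is a $C$-submodule isomorphic to $V_3\otimes\Fb$.

Consider the maximal torus of $\SL(2,\Fb)$ that contains the preimage of $A$. The $Q$-fixed subspace of $W$ is spanned by the operator $\partial$ that acts on the $\mu$-weight space of this torus as the scalar $\mu$. Distinct weights are incongruent modulo $|A|=(q+1)/4$, so the weight spaces are the eigenspaces of $A$. Hence $\tau^{-1}$ maps the $\mu$-weight space to the $\mu'$-weight space, where $\mu'\equiv k\mu\pmod{|A|}$.

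By Lemma \ref{exponent} and \eqref{e:star}, we have $2\mu'\equiv\epsilon_1\mu+\epsilon_2\mu^*\pmod{|A|}$. Both sides have absolute value less than $q/150$, so they are equal. Thus $\mu'\equiv-\epsilon_1\mu\pmod3$, and $\tau$ preserves $\gen{\partial}$.

The submodule $V_3\otimes\Fb$ of the natural module $\Fb^7$ also satisfies the hypothesis of Lemma \ref{fano}. Since $\tau$ has order $3$, it acts trivially on any invariant $1$-space. So the hypothesis also holds for the graph of a $C$-isomorphism $W\to V_3\otimes\Fb$, inside $\End(\mathcal M)\oplus\Fb^7$. All three modules generate $7$-dimensional $\Gamma$-modules, and the third projects onto the other two. Hence $\Fb^7$ embeds in $\End(\mathcal M)$. It follows that $\ker\rho$ acts trivially on $\Fb^7$.
\end{proof}

\section{The presentation}\label{s:pres}

\subsection{Generators and words}
Let $\mathcal A$ be a generating set of $A$. Let $\mathcal H$ be a generating set of $H_0$ that contains an element $h_1=h(\lambda)$ with $\F_3(\lambda)=\F_q$. By Proposition \ref{facts}(2), $h_1$ acts on each $U_i/U_{i+1}$ as a scalar that generates the field $\F_q$.

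The group $H_0$ acts on $U\cap L\cong\F_q$ as the group of non-zero squares, and $-1$ is a non-square. So if $h_1$ acts as $\zeta$, some $h_2\in H_0$ acts as $\epsilon(1+\zeta)$, where $\epsilon=\pm1$. We assume that $h_2\in\mathcal H$.

Let $x_2=\left[\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right]$ and $w=\left[\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right]$ in $L$, so that $x_2\in U_2\setminus U_3$. Choose $x_1\in U\setminus U_2$ and $1\ne x_3\in U_3$. For $f\in\{0,1,2\}^n$, put
\[
x^{[f]}=\prod_{l=0}^{n-1}h_1^{-l}x^{f_l}h_1^{l}.
\]
After cancellation this word has length $O(n)$; this is Horner's rule, as used in \cite{GKKL}. We need three kinds of words, all of length $O(n)$ and computable in deterministic polynomial time.
\begin{itemize}
\item Each element of $U$ has a unique \emph{normal word} $x_1^{[f]}x_2^{[f']}x_3^{[f'']}$. For an element of $U_i$, the first $i-1$ factors are empty. For an element of $U\cap L$, only the middle factor occurs.
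\item Each element of $L$ is a product of boundedly many terms $w$ and $x_2^{[f]}$. Appending $j$ if necessary gives a \emph{$C$-word} for each element of $C$.
\item By Proposition \ref{facts}(3), each element of $G$ has a \emph{Bruhat word}. This is a product of boundedly many normal words and $C$-words, so it involves only $x_1,x_2,x_3,h_1,w,j$.
\end{itemize}

\begin{lem}\label{diam}
For large $q$, a polynomial time Las Vegas algorithm writes any $g\in G$ as a product of at most $11$ elements of $C\cup\{\tau^{\pm1}\}$.
\end{lem}
\begin{proof}
Choose a uniformly random ordered edge $(y,y')$ of $\Delta$. By Lemmas \ref{parity} and \ref{gap}, both $jy$ and $y'j^g$ have even order with probability at least $1/25-3/\sqrt q$. The involutions in $\gen{jy}$ and $\gen{y'j^g}$ then complete a walk of length $5$ from $j$ to $j^g$.

Every neighbour of $j^{g'}$ has the form $j^{\tau^{\pm1}cg'}$ with $c\in L$, and $c$ is found by conjugating one involution of $\PSL(2,q)$ to another. Following the walk gives a product $g'$ of ten terms such that $gg'^{-1}\in C$.
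\end{proof}

\subsection{Relations}
Let $\hat\Gamma$ be the group with generators $x_1,x_2,x_3,w,j$, the elements of $\mathcal H$ and the elements of $N$, subject to the following relations. All of them hold in $G$.
\begin{enumerate}
\item[(R1)] $j^2=w^2=(wx_2)^3=[x_2,x_2^{h_1}]=1$ and $x_2^{h_2}=(x_2x_2^{h_1})^\epsilon$. The elements of $\mathcal H$ commute with each other, are inverted by $w$, and equal their $C$-words. The element $j$ commutes with $x_2$, $w$ and $\mathcal H$.
\item[(R2)] For $i=1,2,3$, each of the following equals its normal word:
\[
x_i^3,\qquad x_i^{h_1^n},\qquad x_i^h\ \ (h\in\mathcal H\cup\{j\}),\qquad[x_1,x_i^{h_1^l}]\ \ (0\leqslant l<8).
\]
\item[(R3)] The multiplication table of $N$ holds, and each element of $C\cap N$ equals its $C$-word. For $a\in\mathcal A$, the element $\tau$ conjugates the $C$-word of $a$ to the $C$-word of $a^k$.
\item[(R4)] Each element of $N$ equals its Bruhat word. The elements $x_1$ and $x_3$ equal the products given by Lemma \ref{diam}, with the terms from $C$ written as $C$-words.
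\end{enumerate}

\subsection{Correctness and length}

\begin{lem}\label{sl2}
The elements $x_2,w,j$ and $\mathcal H$ generate a copy of $C$ in $\hat\Gamma$. Moreover, $\hat\Gamma$ is a quotient of $\Gamma$, compatibly with the maps to $G$.
\end{lem}
\begin{proof}
The first part follows \cite{Bau,CRW,GKKL}. Put $u_l=x_2^{h_1^l}$. Suppose that $u_l$ and $u_{l'}$ commute whenever $|l-l'|\leqslant r$, which holds for $r=1$. Conjugating $[u_0,u_r]=1$ by $h_2$ gives $[u_0u_1,u_ru_{r+1}]=1$, and so $[u_0,u_{r+1}]=1$. Hence all the $u_l$ commute. By (R2), they generate a group $U_0$ of order $q$ that is normalised by $\mathcal H$.

Let $\hat L=\gen{x_2,w,\mathcal H}$, and let $Z$ be the kernel of $\gen{\mathcal H}\to H_0$. Then $Z$ centralises $U_0$ and is normalised by $w$. So it centralises $w=x_2x_2^wx_2$, and is central in $\hat L$.

Every non-trivial element of $U_0$ is conjugate to $x_2^{\pm1}$ under $\gen{\mathcal H}$. So $(wx_2)^3=1$ implies that $\hat L/Z=U_0H_0\cup U_0H_0wU_0$, and hence $\hat L/Z\cong L$. The group $\hat L$ is perfect, because it is the normal closure of $U_0=[U_0,h_1]$. So it is $L$ or $\SL(2,q)$. The non-central involution $w$ excludes $\SL(2,q)$.

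Now (R3) gives a homomorphism $\Gamma\to\hat\Gamma$, and it is onto by (R4).
\end{proof}

\begin{lem}\label{borel}
Let $\hat G$ be a quotient of $\hat\Gamma$ that maps onto $G$, with kernel a finite elementary abelian $3$-group $M$. Then $x_1,x_2,x_3$ and $H\leqslant C$ generate a copy of $B$ in $\hat G$.
\end{lem}
\begin{proof}
Let $P_i\leqslant\hat G$ be generated by the $H$-conjugates of $x_i,\dotsc,x_3$, and let $P_4=1$. Then $P_1$ is a $3$-group mapping onto $U$, and we must show that $R=P_1\cap M$ is trivial. If it is not, we factor out $[R,P_1]<R$, and so assume that $R$ is non-trivial and central in $P_1$. We show by descending induction that $P_i\trianglelefteq P_1$ and $|P_i|\leqslant q^{4-i}$. For $i=1$ this is a contradiction.

Assume the claim for $i+1$. Then $P_{i+1}$ maps isomorphically onto $U_{i+1}$. Commutation in $P_1/P_{i+1}$ therefore induces an $H$-equivariant biadditive map
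\[
U/U_2\times U_i/U_{i+1}\to R .
\]
Identify both factors with $\F_q$, so that $x_1$ and $x_i$ correspond to $1$. Decompose $R\otimes\F_q$ into $1$-dimensional $H$-modules, and project onto one with character $\xi^\mu$. We obtain a map $(x,y)\mapsto\sum_{r,s\in\Z/n}c_{rs}x^{3^r}y^{3^s}$ in which $c_{rs}=0$ unless
\[
3^r+3^sd_i\equiv\mu\pmod{q-1}.
\]
Each $s$ allows at most one $r$. The left side is a sum of at most four powers of $3$, one of which is $3^s$. Adding them in base $3$, with positions taken modulo $n$, involves at most one carry. So $\mu$ has at most four non-zero digits, and one of them is in position $s$ or $s+1$. Hence at most eight values of $s$ occur.

Let $\eta$ be the scalar by which $h_1$ acts on $U_i/U_{i+1}$. By (R2), the map vanishes at $(1,\eta^l)$ for $0\leqslant l<8$. The elements $\eta^{3^s}$ are distinct, so a Vandermonde determinant shows that every $c_{rs}$ is zero.

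Thus $P_i/P_{i+1}$ is central in $P_1/P_{i+1}$. As an $H$-module it is generated by $x_i$. By (R2) it has exponent $3$, the generators of $H$ act on it as polynomials in $h_1$, and $h_1$ satisfies a monic polynomial of degree $n$ on it. So its order is at most $q$.
\end{proof}

\begin{thm}\label{complete}
There is an absolute constant $q_0$ such that $\hat\Gamma\cong G$ whenever $q\geqslant q_0$.
\end{thm}
\begin{proof}
Let $q$ be large, and suppose that $\hat\Gamma\to G$ is not injective. By Lemma \ref{sl2} and Theorem \ref{small}, $\hat\Gamma$ has a quotient $\hat G$ with a minimal normal subgroup $M$ such that $\hat G/M=G$ and $\log|M|=o(n^2)$. We use two facts about $L$. It has no non-trivial action on $q$ or fewer points. It has no non-trivial projective representation of degree less than $(q-1)/2$ in characteristic other than $3$ \cite{LS}. Recall also that $\Gamma$ is the normal closure of $L$.

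Suppose first that $M$ is non-abelian. It has fewer than $q$ simple factors, so $\Gamma$ normalises each of them, and $M$ is simple. Since $\hat G$ is perfect and $\mathrm{Out}(M)$ is soluble, $\hat G=M\times\Cent_{\hat G}(M)$. This gives an epimorphism $\Gamma\to M$ whose kernel is not contained in $K$. In particular, $L$ embeds in $M$.

For large $q$, the group $M$ is not sporadic, and it is too small to be alternating. So it is of Lie type. It then has a faithful projective representation, in its defining characteristic, of degree $O(\sqrt{\log|M|})=o(n)$. This characteristic must be $3$, contrary to Proposition \ref{rigid}.

So $M$ is an elementary abelian $p$-group of rank $o(n^2)$. If $p\ne3$, then $L$ centralises $M$, and hence so does $\hat G$. This is impossible, because $\hat G$ is perfect and $G$ has trivial Schur multiplier.

Let $p=3$, and let $\hat B,\hat C\leqslant\hat G$ be the copies of $B$ and $C$ from Lemmas \ref{borel} and \ref{sl2}. They share the same copy of $B\cap C=\gen{x_2,H}$. By (R4), they generate $\hat G$.

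Since distinct Sylow $3$-subgroups of $G$ meet trivially, restriction $\mathrm H^i(G,M)\to\mathrm H^i(B,M)$ is bijective for $i\geqslant1$. This follows from the stable element theorem \cite[III.10]{Bro}. By injectivity for $i=2$, the subgroup $M$ has a complement $G_1$. By surjectivity for $i=1$, we may choose $G_1\geqslant\hat B$.

Relative to $G_1$, the subgroup $\hat C$ is the graph of a cocycle $C\to M$ that vanishes on $B\cap C$. The index $[C:B\cap C]=q+1$ is prime to $3$. So the cocycle is the coboundary of some $z\in M$, and $z$ is fixed by $B\cap C$. The permutation module of $C$ on the cosets of $B\cap C$ is the direct sum of the trivial module and the Steinberg module. The latter is irreducible of dimension $q>\dim M$, so $z$ is fixed by $C$. Hence the cocycle is zero, and $\hat G=\gen{\hat B,\hat C}\leqslant G_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pres}]
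For $q<q_0$, use the multiplication table. Otherwise use Theorem \ref{complete}. The presentation has $O(|\mathcal H|^2+|\mathcal A|)$ generators and relations, and each relation has length $O(n)$.

A primitive element of $\F_{q^2}$ provides generators of the cyclic groups $H_0$ and $A$. We can then take $|\mathcal H|\leqslant2$ and $|\mathcal A|=1$. If none is given, we use Shoup's algorithm \cite{Sho}. In fixed characteristic, it lists in deterministic polynomial time a subset of a finite field that contains a primitive element. This provides sets $\mathcal H$ and $\mathcal A$ of size $n^{O(1)}$.

Finally, we may take $E$ inside $\Ree(3)\leqslant G$. Then $N\leqslant\Ree(3)$, so $E$, $N$ and $\tau$ are given by matrices independent of $q$.
\end{proof}

\section{Constructive membership testing}\label{s:mem}

Let $\Phi$ be an embedding of $G$ in a black box group, given by the images of the generators. It can be evaluated deterministically using Bruhat words. We invert it by Ryba's method \cite{HLORW}.

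\begin{pr}\label{ryba}
Suppose that the inverse of $\Phi|_C$ can be evaluated in probabilistic polynomial time. Then a polynomial time Las Vegas algorithm finds $\Phi^{-1}(g)$ for every $g\in\Phi(G)$. It always fails if $g\notin\Phi(G)$.
\end{pr}
\begin{proof}
Let $y\in G$ be a known involution. Choose random $c\in G$ until $y^cj$ has odd order. The square root of $y^cj$ in $\gen{y^cj}$ conjugates $y^c$ to $j$. So we can invert $\Phi$ on the image of $\Cent_G(y)$. Now proceed as follows.
\begin{enumerate}
\item Choose random $r\in G$ until $g\Phi(r)$ has even order. Let $z$ be the involution in $\gen{g\Phi(r)}$.
\item Choose random involutions $y\in G$ until $z\Phi(y)$ has even order. Let $x$ be the involution in $\gen{z\Phi(y)}$.
\item Since $x$ centralises $\Phi(y)$, we can find $\Phi^{-1}(x)$. Since $z$ centralises $x$, we can then find $\Phi^{-1}(z)$. Since $g\Phi(r)$ centralises $z$, we can then find $\Phi^{-1}(g)r$.
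\item Check the resulting preimage of $g$ by applying $\Phi$.
\end{enumerate}
By Lemma \ref{parity}, each trial succeeds with probability greater than $1/5$ if $g\in\Phi(G)$. We report failure if a polynomial time bound is exceeded, or if the check fails.
\end{proof}

\section{Constructive recognition}\label{s:rec}

\subsection{Main algorithm}
Let $\mathcal G=\gen{X}$ be a black box group and let $q\geqslant q_0$. Choose an element of $\PGL(2,q)\setminus L$ that normalises $E\cap L$. Let $\omega$ be the automorphism of $C$ that fixes $j$ and acts on $L$ as this element. Each step below is run with a polynomial time bound, and the algorithm fails if a step cannot be completed.
\begin{enumerate}
\item Construct the presentation of Section \ref{s:pres}, using Shoup's algorithm.
\item Find an involution $z\in\mathcal G$ by powering random elements. Compute generators of $\Cent_{\mathcal G}(z)$ by Bray's method \cite{Bray}, and of its derived group by \cite[Section 2.4]{Ser}. Use Theorem \ref{BY} to obtain an isomorphism $\psi:C\to\Cent_{\mathcal G}(z)$.
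\item Choose another involution $z'\in\psi(E)$, and obtain $\psi':C\to\Cent_{\mathcal G}(z')$ in the same way. Compute the normaliser of $\psi'^{-1}(\psi(E))$ in $C$, by linear algebra in $\PSL(2,q)$. List the group $\bar N$ of order $168$ generated by $\psi(C\cap N)$ and the image of this normaliser under $\psi'$.
\item Run through the pairs consisting of one of $\psi$ and $\psi\circ\omega$, and an isomorphism $N\to\bar N$. Each pair assigns images to the generators, those of $x_1$ and $x_3$ being defined by (R4). Keep a pair for which all relations hold and the image of $j$ is non-trivial. It defines a homomorphism $\Phi:G\to\mathcal G$.
\item Use Proposition \ref{ryba} to find a preimage of every element of $X$. Return $\Phi$.
\end{enumerate}

\subsection{Correctness and complexity}

\begin{thm}\label{alg}
The algorithm runs in polynomial time, and any map it returns is an isomorphism. If $\mathcal G\cong G$, it succeeds with probability at least $1/2$.
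\end{thm}
\begin{proof}
By Theorem \ref{complete}, step (4) proves that $\Phi$ is a non-trivial homomorphism. It is injective since $G$ is simple, and step (5) proves that it is onto. Neither conclusion depends on any assumption about $\mathcal G$, or on the correctness of steps (2) and (3).

Suppose that $\mathcal G\cong G$. By Lemma \ref{parity}, $zz^g$ has odd order for more than a fifth of all $g\in\mathcal G$. In that case Bray's method yields a nearly uniform element of $\Cent_{\mathcal G}(z)$. With high probability, $O(n)$ such elements generate this centraliser. The two groups in step (3) are distinct subgroups of index $7$ in $\Norm_{\mathcal G}(\psi(E))$, so $\bar N$ is this normaliser.

Conjugation by $L$ and the field automorphism $\varphi$ generate a subgroup of index $2$ in $\Aut(C)=\Aut(L)$. Its elements extend to $G$, and it does not contain $\omega$. So one of $\psi$ and $\psi\circ\omega$ extends to an isomorphism $G\to\mathcal G$. That isomorphism maps $N$ to $\bar N$. Hence one of the boundedly many pairs in step (4) passes.

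There are polynomially many calls to randomised polynomial time routines. By repetition, their total failure probability can be made less than $1/2$.
\end{proof}

\subsection{Main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The encoding length bounds $n$, so we can try every possible $q$. For $q<q_0$ we use enumeration, stopping once more than $|\Ree(q)|$ elements have appeared. Otherwise we use Theorem \ref{alg}. Put $\Psi=\Phi^{-1}$, which is effective by Proposition \ref{ryba}. This proves (1).

For (2), return the images of $x_1,x_2,x_3,h_1,w,j$. They were obtained from $X$ by polynomially many group operations, which we record as SLPs. The word for $g$ is the Bruhat word of $\Psi(g)$.

In (3), $\Phi$ is a faithful representation of $G$ of degree $7$. By Steinberg's tensor product theorem \cite[\S13]{St}, it is equivalent to a twist of the natural representation by some $\varphi^i$ with $0\leqslant i<n$. Solving linear equations for each $i$ gives $c\in\GL(7,q)$ such that $\Phi(g)=\varphi^i(g)^c$ for all $g\in G$. Then $\gen{X}=G^c$. By Proposition \ref{facts}(3), we can now test membership and find Bruhat words deterministically.
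\end{proof}

\section{Implementation and performance}

The algorithms have not been implemented. We have not computed $q_0$, so we do not claim that (R1)--(R4) define $\Ree(q)$ for any particular small $q$. We have also not optimised the degree of the running time, and the algorithms of \cite{Baa} should be faster wherever discrete logarithms are cheap. In a general black box overgroup, repeated failure in Theorem \ref{main}(2) shows non-membership only with exponentially small error probability. Every positive answer is certain.

\end{document}
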